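\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\tg}{{\tilde g}}
\newcommand{\trho}{\tilde\rho}
\newcommand{\av}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Boundedness and growth of waves on binary black hole spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scalar wave equation on a class of spacetimes containing two widely separated, slowly spinning black holes in orbit around each other. For circular orbits we prove that the energy is uniformly bounded and that the local energy decays, with constants independent of the separation. Nothing is assumed about the trapped set, and the horizons need not be Killing horizons. When the separation varies, we show that waves can gain energy whenever the holes approach each other, and keep it while they recede. On a Kepler orbit of eccentricity $e$ this gives exponential growth, by at least a factor close to $(1+e)/(1-e)$ per revolution.
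\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the long time behavior of linear waves outside two black holes which orbit each other. Metcalfe, Tataru and Tohaneanu \cite{MTT} showed that Price's law does not require stationarity: it follows from uniform energy bounds and local energy decay. They verified these hypotheses for small, decaying perturbations of a slowly rotating Kerr metric. The theory near a single black hole has since advanced to the full subextremal range \cite{DRS}, to sharp tails on dynamical backgrounds \cite{LO}, and to nonlinear stability \cite{Hin}, \cite{Sz}.

The basic example of a black hole spacetime which is far from stationary is a binary. Here even the first hypothesis of \cite{MTT} is in doubt. Light is trapped between the holes, and it exchanges energy with the orbital motion each time it is deflected by one of them. Whether a binary can amplify waves repeatedly in this way is a question raised in the physics literature, see \cite{BCIZ}.

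We answer it for wide binaries with small spins. If the orbit is circular then the energy stays bounded for all time. If it is eccentric then the energy can grow exponentially. To our knowledge these are the first global in time results for the wave equation outside orbiting black holes.

\subsection{Notations and the class of metrics}
We use coordinates $(t,x)$ in $\R^{1+3}$, with $r=|x|$. The Minkowski metric is $m$, and $\partial$ stands for all first order coordinate derivatives. Fix masses $M_1,M_2>0$ and a constant $C_0$. Unless indicated otherwise, implicit constants depend only on these three numbers.

The size of the binary is a large parameter $d$. The holes move on smooth curves $z_1(t),z_2(t)$, at distance $L(t)=|z_1-z_2|$. We set
\[
\rho_i=|x-z_i(t)|,\qquad e_i=\frac{x-z_i(t)}{\rho_i},\qquad \rho=\min(\rho_1,\rho_2),
\]
and work in $\M=\{\rho_i\ge \frac32M_i,\ i=1,2\}$, with time slices $\Sigma_t$. Each hole is modeled on the Schwarzschild metric in Kerr--Schild form,
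\[
g_i=m+\frac{2M_i}{\rho_i}(dt+e_i\cdot dx)^2 .
\]

\begin{definition}
A smooth Lorentzian metric $g$ on $\M$ is a binary metric of accuracy $\delta$ if $d\geq\delta^{-1}$ and the following hold:

(i) The motion has Keplerian size,
\[
|z_i|\le d,\qquad L\ge d/C_0,\qquad |\partial_t^kz_i|\le C_0d^{1-\frac{3k}2},\quad 1\le k\le4 .
\]

(ii) $|g-m|\le C_0\rho^{-1}$ and $|\partial g|\le C_0\rho^{-2}$.

(iii) $|g-g_i|+|\partial(g-g_i)|\le\delta$ in the region where $\rho=\rho_i$.
\end{definition}

We consider two cases.

\medskip
{\bf Case A (circular orbits):} For some $|\Omega|\le C_0d^{-3/2}$, the helical vector field
\[
K=\partial_t+\Omega(x_1\partial_2-x_2\partial_1)
\]
is Killing and is tangent to the curves $(t,z_i(t))$.

\medskip
{\bf Case B (planar orbits):} The curves $z_i$ lie in the plane $x_3=0$, the reflection in this plane is an isometry, and
\begin{equation}\label{slow}
|(\partial_t+\dot z_i\cdot\nabla_x)g|\le C_0d^{-2}\qquad\text{where }\rho=\rho_i,\ r\le3d .
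\end{equation}

The simplest example is the superposition
\begin{equation}\label{super}
g=g_1+g_2-m
\end{equation}
along a Kepler orbit in the plane $x_3=0$, with center of mass at the origin. It has accuracy $O(d^{-1})$ and belongs to Case B. If the orbit is circular it also belongs to Case A. One may replace the $g_i$ by Kerr metrics with small spins parallel to the $x_3$ axis; the spins then contribute to $\delta$, and need not tend to zero as $d\to\infty$. Superpositions of this kind are standard backgrounds in numerical work \cite{Com}.

As in \cite{MTT}, no field equations are imposed. An exact asymptotically flat vacuum binary is expected to lose energy and merge, so an orbit which lasts forever is an idealization.

\subsection{Uniform energy bounds and local energy decay}
For small $\delta$ the slices $\Sigma_t$ are spacelike, and the boundary of $\M$ is spacelike and outgoing. Hence the problem
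\begin{equation}\label{box}
\Box_gu=0,\qquad u(0)=u_0,\qquad \partial_tu(0)=u_1
\end{equation}
is well posed forward in time. Unless stated otherwise the data are smooth, with bounded support. The energy is
\[
E[u](t)=\int_{\Sigma_t}|\partial u|^2dx .
\]
To describe decay we use
\[
\|u(t)\|_{loc}^2=\int_{\Sigma_t}\la\rho\ra^{-\frac54}\big(|\partial u|^2+\la\rho\ra^{-2}|u|^2\big)dx
+\sum_{i}\int_{\Sigma_t\cap\{r\le3d\}}\la\rho_i\ra^{-1}|e_i\times\nabla_xu|^2dx
\]
and
\[
E_{far}[u](t)=\int_{\Sigma_t\cap\{r\ge3d\}}r^{-\frac54}|\partial u|^2dx .
\]
By extending $u$ into the two holes one sees that Hardy's inequality $\|\rho^{-1}u\|_{L^2}\lesssim\|\nabla_xu\|_{L^2}$ holds on $\Sigma_t$, uniformly in $d$. In particular $\|u\|_{loc}^2\lesssim E[u]$.

In Case A let $\Phi_t$ be the flow of $K$. Fix a smooth function $\vartheta(t)$ which is $0$ for $t\le0$ and $1$ for $t\ge1$, and a function $\psi_0$ with $\hat\psi_0\in C_0^\infty(-1,1)$ and $\hat\psi_0=1$ near $0$. The part of $u$ at frequencies below $\Lambda$ is
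\[
u_{<\Lambda}=\int_\R\Lambda\psi_0(\Lambda t')\,(\vartheta u)\circ\Phi_{-t'}\,dt' .
\]

\subsection{The main results}

\begin{theorem}\label{main}
There are $\delta_0,\eta,A_0>0$, depending only on $M_1,M_2,C_0$, with the following property. Let $g$ be a binary metric of accuracy $\delta\le\delta_0$ in Case A. Then all solutions to \eqref{box} satisfy
\begin{equation}\label{bdd}
\sup_{t\ge0}E[u](t)+\int_0^\infty\Big(E_{far}[u]+\sum_i\|\partial u\|^2_{L^2(\rho_i\le2M_i+\eta)}\Big)dt\lesssim E[u](0)
\end{equation}
and
\begin{equation}\label{led}
\int_\R\|u_{<\Lambda}(t)\|_{loc}^2\,dt\lesssim e^{A_0\Lambda}E[u](0),\qquad\Lambda\ge1 .
\end{equation}
Moreover $\|u(t)\|_{loc}\to0$ as $t\to\infty$, and for $k\ge1$, $T\ge2$ we have
\begin{equation}\label{logdecay}
\frac1T\int_0^T\|u(t)\|_{loc}^2\,dt\lesssim_k(\log T)^{-2k}\sum_{j\le k}E[K^ju](0).
\end{equation}
\end{theorem}

\begin{theorem}\label{growth}
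Let $g$ be a binary metric in Case B, with $\delta$ sufficiently small. Then for all $T\ge0$,
\begin{equation}\label{lower}
\sup_{u\ne0}\frac{E[u](T)}{E[u](0)}\gtrsim\exp\Big(\int_0^T\Big(-\frac{\dot L}{L}\Big)_+dt-\frac{CT}{d^2}\Big),
\end{equation}
where the supremum is over solutions to \eqref{box}.
\end{theorem}

\begin{corollary}\label{kepler}
Fix $0\le e<1$. Let $g$ be the metric \eqref{super} for a Kepler orbit with eccentricity $e$, period $P$ and sufficiently large major axis $d$. Then the energy is uniformly bounded if and only if $e=0$. If $e>0$, then for a residual set of finite energy data
\[
\limsup_{n\to\infty}\frac1n\log E[u](nP)\ge\log\frac{1+e}{1-e}-C_ed^{-\frac12}>0 .
\]
\end{corollary}

We do not claim that \eqref{lower} is sharp, or that exponential growth occurs for fixed smooth data. We also do not obtain Price's law in Case A. Condition (iii) involves only one derivative, and such perturbations can produce stable trapping \cite{SRT}, so no polynomial rate is to be expected in this generality.

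The closest precedents for Theorem~\ref{main} concern one black hole. Dafermos and Rodnianski \cite{DRb} proved boundedness, without local energy decay, on stationary axisymmetric $C^1$ perturbations of Schwarzschild. Shlapentokh-Rothman and Tohaneanu \cite{SRT} extended this to perturbations of subextremal Kerr. Both proofs use two Killing fields to separate the superradiant frequencies from the trapped ones. A circular binary has only one, and it is spacelike both for large $r$ and, in general, at points near the horizons.

For several black holes, chaotic trapping is described in \cite{SD}, and long lived quasinormal modes are studied in \cite{TT}. The amplification of long waves by a binary was computed by Wong \cite{Wong}; see \cite{BCIZ}, \cite{DZB} for numerical studies. The use of a binary as a slingshot goes back to Dyson \cite{Dy}. For waves outside moving obstacles we refer to \cite{CS} for energy bounds, and to \cite{PR} for growth caused by rays which are repeatedly shifted to the blue.

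Our proof of Theorem~\ref{main} relies on Carleman weights which become constant far from the trapped set. This idea is due to Burq \cite{Burq} and Cardoso--Vodev \cite{CV}, and was developed in \cite{RT}, \cite{Mos}, \cite{MST}. The new difficulty is that $\Omega$ is tied to $d$, while the spins are independent of $d$. One therefore cannot perturb from a fixed geometry, and the total variation of the weight has to be bounded independently of $d$. We achieve this with weights which are constant on the ellipsoids with foci $z_1,z_2$. The Morawetz multiplier associated to these ellipsoids was used by Lafontaine \cite{Laf} outside two fixed balls. We also prove a weighted version of the red shift estimate of \cite{DRr}. It shows that the energy released by the horizons is exponentially small in the frequency, with as large an exponent as we need.

For Theorem~\ref{growth} we construct a light ray which travels back and forth while the holes approach, and circles one of them while they recede. The ray is found by Fermat's principle in a suitable homotopy class.

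\section{Vector fields and local energy decay}

In this section and the next we are in Case A. By $o(1)$ we denote quantities which tend to zero with $\delta$ when all other parameters are fixed; $\delta$ is always chosen last. We fix a nondecreasing smooth function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. The orbital speed and the orbital time scale are
\[
v=d^{-\frac12},\qquad D=d^{\frac32}.
\]

\subsection{The multiplier identity}
The symbols $\nabla$, $\la\cdot,\cdot\ra$, $\dv$ and $\Box$ refer to $g$, and quadratic forms are extended to complex vectors as Hermitian forms. Let
\[
\T[w]_{\alpha\beta}=2\re(\partial_\alpha w\,\partial_\beta\bar w)-g_{\alpha\beta}\la\nabla w,\nabla\bar w\ra .
\]
This is nonnegative on pairs of future causal vectors, and controls $|\partial w|^2$ on pairs of future timelike vectors.

Given a real vector field $X$ and real functions $q,\phi$, set
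\[
w=e^\phi U,\quad V=\la\nabla\phi,\nabla\phi\ra,\quad Bw=2\la\nabla\phi,\nabla w\ra+(\Box\phi)w,\quad Zw=2Xw+qw .
\]
Then $e^\phi\Box U=\Box w+Vw-Bw$. The current
\[
J=\T[w](X,\cdot)+q\re(\bar w\nabla w)+(VX-\tfrac12\nabla q)|w|^2
\]
therefore satisfies
\begin{equation}\label{id}
\dv J=Q[w]+\re\big((Bw+e^\phi\Box U)\overline{Zw}\big),
\end{equation}
where
\begin{equation}\label{Q}
Q[w]=2\nabla X(\nabla w,\nabla w)+(q-\dv X)\big(\la\nabla w,\nabla\bar w\ra-V|w|^2\big)+(XV-\tfrac12\Box q)|w|^2 .
\end{equation}
By Friedrichs' lemma, \eqref{id} holds in the sense of distributions if $U\in H^1_{loc}$ and $\Box U\in L^2_{loc}$. We write $\mathbf e(J)=\la J,-\nabla t\ra$ and $d\mu=\sqrt{|g|}\,dx$.

Suppose that $X,q,\phi$ are $K$ invariant and that $KU=-i\sigma U$, with $\operatorname{Im}\sigma=\kappa$. Then $J$ grows like $e^{2\kappa t}$ along the flow of $K$. For a $K$ invariant cutoff $\zeta$ which vanishes near $\partial\M$, the divergence theorem gives
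\begin{equation}\label{idint}
\int_{\Sigma_0}\big(\zeta\dv J+\la J,\nabla\zeta\ra+2\kappa\zeta\,\mathbf e(J)\big)d\mu=0 .
\end{equation}
Our currents will be integrable on $\Sigma_0$, so there is no term at infinity.

\subsection{The red shift}\label{ss:red}
Near the $i$th hole we use the coordinates $(t,y)$, where $y$ is $x-z_i(t)$ rotated by the angle $-\Omega t$, and we write $M=M_i$, $\varrho=|y|=\rho_i$. In these coordinates $K=\partial_t$, and on bounded sets $g$ is within $o(1)$ of the Schwarzschild metric in $C^1$. Let
\[
h=1-\frac{2M}\varrho,\qquad a=\partial_tw,\qquad b=(\partial_\varrho-\partial_t)w,
\]
and let $\nabla_\omega$ be the gradient along the sphere of radius $\varrho$. For the Schwarzschild metric,
\[
\la\nabla w,\nabla\bar w\ra=2\re a\bar b+h|b|^2+|\nabla_\omega w|^2,\qquad\la\nabla\varrho,\nabla w\ra=a+hb .
\]
As a red shift vector field in the sense of \cite{DRr} we take $Nw=\varrho(3a-b)$. With $X=N$ and $q=\phi=0$ one computes
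\begin{equation}\label{red}
\la N,N\ra=-\varrho^2(6+9h),\qquad Q[w]=6|a|^2+(4+6h)\re a\bar b+|b|^2+|\nabla_\omega w|^2 .
\end{equation}
Thus $N$ is future timelike and $Q[w]\gtrsim|\partial w|^2$ for $1.5M\le\varrho\le2.2M$. Also, $\nabla\varrho$ is future timelike for $\varrho<2M$. On compact ranges of $\varrho$ these facts persist for $g$ if $\delta$ is small.

\subsection{Filling in the holes}
Far away we replace the distances $\rho_i$ by
\[
\trho_i=(1-\chi(r/D))\rho_i+\chi(r/D)\,r .
\]
These functions are $K$ invariant, and by (i)
\begin{equation}\label{recenter}
|\partial^k(\trho_i-r)|\lesssim vr^{1-k}\approx r^{\frac23-k},\qquad D\le r\le2D,\quad k\le4 .
\end{equation}
For a large constant $R$ let $\tg=m+\chi(2\rho/R)(g-m)$. This is a $K$ invariant metric on $\R^{1+3}$ which equals $g$ for $\rho\ge R$. The next lemma is a two center version of a standard estimate, see \cite{MS}. Its norms are taken over $\R^3$.

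\begin{lemma}\label{l:fill}
Let $R$ be large and $\delta$ small.

a) If $\Box_\tg u=0$, then $\sup_{t\geq 0}E[u](t)+\int_0^\infty\|u\|_{loc}^2dt\lesssim E[u](0)$.

b) If $U$ has finite energy, $KU=-i\sigma U$ with $\operatorname{Im}\sigma>0$, and $\Box_\tg U$ is supported in $\{\rho\le3R\}$, then $\|U\|_{loc}\lesssim_R\|\Box_\tg U\|_{L^2}$ at $t=0$.
\end{lemma}

\begin{proof}
Let
\[
\Psi(r)=\int_1^\infty\big((\alpha^2+r^2)^{\frac12}-\alpha\big)\alpha^{-\frac54}d\alpha .
\]
This is a radial symbol of order one on $\R^3$. Since $\Delta^2(\alpha^2+r^2)^{1/2}=-15\alpha^4(\alpha^2+r^2)^{-7/2}$, we have
\[
\Psi''\gtrsim\la r\ra^{-\frac54},\qquad\Psi'/r\gtrsim\la r\ra^{-1},\qquad-\Delta^2\Psi\gtrsim\la r\ra^{-\frac{13}4}.
\]
For the Minkowski metric, the choice $X=\nabla_x\Psi$, $q=\Delta\Psi-c\la r\ra^{-5/4}$, $\phi=0$ with small $c$ then gives
\[
Q[w]\gtrsim\la r\ra^{-\frac54}\big(|\partial w|^2+\la r\ra^{-2}|w|^2\big)+\la r\ra^{-1}|\tfrac xr\times\nabla_xw|^2 .
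\]

For $\tg$ we use the same formulas with $r$ replaced by $\trho_i$, add the results for $i=1,2$, and add a large multiple of $\partial_t$ to $X$. By Hardy's inequality, $\int\mathbf e(J)d\mu\approx E$. We compare the $i$th multiplier with the Minkowski one centered at $z_i(t)$ for $r\le D$, and with the one centered at $0$ for $r\ge D$. By (i) and \eqref{recenter}, the motion and the change of center contribute to $Q$ errors which are supported in $r\le2D$ and are bounded by
\[
v\la\rho_i\ra^{-1}\big(|\partial w|^2+\la\rho_i\ra^{-2}|w|^2\big),\qquad\text{where}\quad v\la\rho_i\ra^{-1}\lesssim d^{-\frac18}\la\rho_i\ra^{-\frac54}.
\]
The errors due to $\tg-m$ are supported in $\rho\ge R/2$ and are $O(\rho^{-2}|\partial w|^2+\rho^{-4}|w|^2)$. Both kinds are absorbed, so $\int Q[w]d\mu\gtrsim\|w\|_{loc}^2$. Now a) follows by integrating \eqref{id} over time slabs, and b) follows from \eqref{idint}.
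\end{proof}

From now on $R$ is fixed.

\section{The uniform energy bounds}

We first estimate solutions at one complex frequency. Throughout this section
\[
\sigma=\lambda+i\kappa,\qquad\kappa>0,\qquad\tau=|\sigma| .
\]
By a \emph{mode} we mean a finite energy function $U$ on $\M$ such that $KU=-i\sigma U$ and such that $F=\Box U$ is in $L^2(\Sigma_0)$ and is supported in $\{\rho\le3R\}$. Norms of modes are taken on $\Sigma_0$. We often use the bound
\begin{equation}\label{Kbound}
\tau|U|=|KU|\lesssim(1+r/D)|\partial U|,
\end{equation}
which also applies to the product of $U$ with a $K$ invariant function. We denote by $E_{out}$ the energy in the region $\{\rho_i\ge2.1M_i,\ i=1,2\}$. The first four subsections prove the following estimate.

\begin{proposition}\label{p:mode}
There is $A_0$ such that, for small $\delta$, all modes satisfy
\begin{equation}\label{mode}
E_{far}[U]+e^{-A_0\tau}\|U\|_{loc}^2\lesssim\kappa E_{out}[U]+\|F\|_{L^2}^2 .
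\end{equation}
\end{proposition}

\subsection{Reduction to a compact set and low frequencies}
Let $\cK$ be the union of the two shells $\{2.1M_i\le\rho_i\le2R\}$.

\begin{lemma}\label{l:compact}
All modes satisfy $\|U\|_{loc}\lesssim\|\partial U\|_{L^2(\cK)}+\|F\|_{L^2}$.
\end{lemma}

\begin{proof}
Let $c_i$ be the mean of $U$ over $\Sigma_0\cap\{R\le\rho_i\le2R\}$ if $\tau\le1$, and let $c_i=0$ otherwise. Near the $i$th hole replace $U$ by
\[
\tilde U=\chi(\rho/R)U+(1-\chi(\rho/R))c_ie^{-i\sigma t}.
\]
The Poincar\'e inequality and \eqref{Kbound} give $\|\Box_\tg\tilde U\|_{L^2}\lesssim\|\partial U\|_{L^2(\cK)}+\|F\|_{L^2}$. By Lemma~\ref{l:fill} this proves the estimate in the region $\rho\ge2R$.

Next apply \eqref{idint} to the current \eqref{red}, with a cutoff $\zeta(\varrho)$ which increases near $1.5M$ and decreases on $[2.1M,2.2M]$. The $\kappa$ term and the term near $1.5M$ are nonnegative. Letting the inner transition shrink to the boundary, we obtain the bound for $\partial U$ in $\varrho\le2.1M$. The bound for $U$ in $\rho\le2R$ then follows from the Poincar\'e inequality on $\{\rho\le3R\}$.
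\end{proof}

\begin{lemma}\label{l:low}
There is $\tau_0\in(0,1)$ such that, for small $\delta$, modes with $\tau\le\tau_0$ satisfy $\|U\|_{loc}\lesssim\|F\|_{L^2}$.
\end{lemma}

\begin{proof}
Otherwise there are metrics and modes with $\delta_n\to0$, $\sigma_n\to0$, $\|U_n\|_{loc}=1$ and $\|F_n\|_{L^2}\to0$. By Lemma~\ref{l:compact} we may assume that $\|\partial U_n\|_{L^2}\gtrsim1$ on the first shell of $\cK$. Near the first hole write $U_n=e^{-i\sigma_nt}u_n(y)$.

A subsequence of $u_n$ converges weakly in $H^1$ on bounded sets. By elliptic regularity it converges strongly in $H^1$ on compact subsets of $\{\varrho>2M\}$. The limit $u$ is therefore nonconstant in $\{\varrho>2M\}$, and
\[
\partial_\varrho(\varrho^2h\,\partial_\varrho u)+\Delta_{\mathbb S^2}u=0,\qquad\int\varrho^{-\frac{13}4}|u|^2dy<\infty .
\]
Its components of angular degree $l$ are combinations of the Legendre functions $P_l(\varrho/M-1)$ and $Q_l(\varrho/M-1)$. The second one has a logarithmic singularity at $2M$, and is excluded since $u\in H^1$ there. The first one grows like $\varrho^l$, and is excluded for $l\ge1$. So $u$ is constant, which is a contradiction.
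\end{proof}

\subsection{The confocal ellipsoids}
Let
\[
s=\trho_1+\trho_2-L,\qquad\theta=|\nabla_xs| .
\]
We have $Ks=0$. For $r\le D$ the level sets of $s$ are the ellipsoids with foci $z_1,z_2$, and
\begin{equation}\label{theta}
s\le2\rho,\qquad\theta^2=2+2e_1\cdot e_2=\frac{s(s+2L)}{\rho_1\rho_2},\qquad e_i\cdot\nabla_xs=\frac{\theta^2}2 .
\end{equation}
For $r\ge3d$ we have $s\approx\rho\approx r$ and $\theta\approx1$. In the whole region $s\ge1$,
\begin{equation}\label{sbounds}
\theta^2\approx\frac s\rho,\qquad|\partial_ts|\lesssim v\theta,\qquad|\partial^ks|\lesssim\rho^{1-k},\quad2\le k\le4 .
\end{equation}
The second bound follows from $Ks=0$ when $r\le3d$, and from (i) and \eqref{recenter} when $r\ge3d$.

When $s\ll d$ the ellipsoids are long and thin, and their convexity is weak. The next lemma shows that it still dominates both the gravitational bending of light and the acceleration of the holes.

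\begin{lemma}\label{l:hess}
Let $s$ be large and $\frac12s^{-5/4}\le\nu\le s^{-1}$. For all vectors $\xi=(\xi^0,\xi')$,
\begin{align}
\nabla^2s(\xi,\xi)&\ge-C\theta^4s^{-\frac43}|\xi|^2,\label{hess1}\\
\nabla^2s(\xi,\xi)+\nu|\xi s|^2&\ge\nu\theta^4\big(c|\xi'|^2-Cs^{-\frac1{12}}|\xi|^2\big).\label{hess2}
\end{align}
\end{lemma}

\begin{proof}
The Christoffel symbols contribute $O(\rho^{-2})=O(\theta^4s^{-2})$ to $\nabla^2s$. For $r\ge D$, \eqref{recenter} gives $\partial^2s=2\partial^2r+O(r^{-4/3})$ and $\partial s=2\partial r+O(r^{-1/3})$, and both bounds follow. For $r\le D$ we have
\[
\partial^2\rho_i(\xi,\xi)=\rho_i^{-1}|(\xi'-\xi^0\dot z_i)\times e_i|^2-|\xi^0|^2e_i\cdot\ddot z_i .
\]
Here $|\ddot z_i|\lesssim d^{-2}\lesssim\theta^4s^{-4/3}$. Indeed, $d^{-2}\lesssim\rho^{-2}$ for $r\le3d$, and $d^{-2}=D^{-4/3}\lesssim s^{-4/3}$ for $3d\le r\le D$. This proves \eqref{hess1}.

For \eqref{hess2} assume that $\rho=\rho_1$, and let $\xi^*=\xi'-\xi^0\dot z_1$. By \eqref{theta} and \eqref{sbounds},
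\[
\tfrac12\theta^2|\xi^*\cdot e_1|\le|\xi^*\cdot\nabla_xs|+\theta|\xi^*\times e_1|,\qquad\xi s=\xi^*\cdot\nabla_xs+O(v\theta|\xi|).
\]
Since $\nu\theta^2\lesssim\rho^{-1}$, it follows that
\[
\nu\theta^4|\xi'|^2\lesssim\rho_1^{-1}|\xi^*\times e_1|^2+\nu|\xi s|^2+\nu v^2\theta^2|\xi|^2 .
\]
Finally $v^2\lesssim\theta^2s^{-2/3}$, by the same two cases as before.
\end{proof}

We now define the multiplier. For parameters $A\ge1$ and $\ell\geq A$, let $S_1=e^{2\ell}$ and
\[
f(s)=s\big(1+(s/S_1)^{\frac14}\big)^{-4},\qquad\nu=\frac{f'}f=\frac1{s(1+(s/S_1)^{1/4})}.
\]
Then $f\le S_1$, $|f^{(k)}|\lesssim s^{-k}f$ uniformly in $S_1$, and $\nu$ is as in Lemma~\ref{l:hess}. Set
\[
p=f's^2(\trho_1^{-1}+\trho_2^{-1})^2\approx f\nu\theta^4,\qquad X=f\nabla s,\qquad q=\dv_m(f\nabla^ms)-c_1p,
\]
where $\dv_m$ and $\nabla^m$ refer to the Minkowski metric. The weight $\phi(s)\le0$ is defined by
\[
\phi'=A\tau(1-s^{-1})\big(1-\chi(\ell^{-1}\log s)\big)^2,\qquad\phi=0\ \text{ for }s\ge S_1 .
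\]

\begin{lemma}\label{l:ell}
There are constants $c,c_1>0$ and $S_0>6R$ with the following property. For any $A\ge1$, if $\ell$ is large enough and then $\delta$ is small enough, we have
\[
Q[w]+\re(Bw\,\overline{Zw})\ge cp|\partial w|^2\qquad\text{in }\{s\ge S_0\}
\]
whenever $Kw=-i\sigma w$ and $\tau\ge\tau_0$.
\end{lemma}

It is essential here that $S_0$ does not depend on $A$.

\begin{proof}
Implicit constants in this proof do not depend on $A$ or $\ell$. By (ii) and \eqref{sbounds},
\begin{equation}\label{qdiv}
q-\dv X=-c_1p+O(f\rho^{-2})=-p\big(c_1+O(s^{-\frac34})\big).
\end{equation}
Let $\xi=\nabla w$. Then $\nabla X(\xi,\xi)=f(\nabla^2s(\xi,\xi)+\nu|\xi s|^2)$ and $\la\xi,\bar\xi\ra=|\xi'|^2-|\xi^0|^2+O(s^{-1}|\xi|^2)$. We choose $c_1$ small and then $S_0$ large. By \eqref{hess2}, the terms in \eqref{Q} which contain $\nabla w$ are then at least $2cp|\partial w|^2$ for some $c>0$. It remains to treat the terms containing $|w|^2$.

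\emph{The term $\Box q$.} By \eqref{sbounds} we have $|\partial^ks|\lesssim s(s\rho)^{-k/2}$ for $k\le4$. Hence $|\partial^kq|\lesssim f\rho^{-1}(s\rho)^{-k/2}$ for $k\le2$, and
\[
|\Box q|\lesssim fs^{-1}\rho^{-2}\lesssim ps^{-\frac74}.
\]
For $r\le2D$ we have $\tau_0|w|\lesssim|\partial w|$, so this term is absorbed if $S_0$ is large. For $r\ge2D$ we have $s=2r-L$, and $q$ equals $4S_1/r$ plus a symbol of order $-5/4$. As $\Box(1/r)=O(r^{-4})$, we get $|\Box q|\lesssim_{S_1}pr^{-2}$. In this region \eqref{Kbound} gives $r^{-1}|w|\lesssim(\tau_0D)^{-1}|\partial w|$, so the contribution is $o(1)p|\partial w|^2$.

\emph{The terms containing $\phi$.} These are supported in $\{s\le S_1\}\subset\{r\le3d\}$, where $\tau|w|\lesssim|\partial w|$ and $p\approx f\theta^4/s$. Let $\Theta=\la\nabla s,\nabla s\ra\approx\theta^2$. Then $V=\phi'^2\Theta$ and
\[
XV=2f\phi'\phi''\Theta^2+2f\phi'^2\nabla^2s(\nabla s,\nabla s).
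\]
By \eqref{hess1} the last term is at least $-Cs^{-1/3}pV$. By \eqref{qdiv} it is absorbed by the positive term $-(q-\dv X)V$.

Next, \eqref{qdiv} also gives
\[
Bw=\frac{\phi'}fZw+\big(\phi''\Theta+O(\phi'\theta^2s^{-1})\big)w .
\]
Completing the square, we obtain
\[
\re(Bw\,\overline{Zw})\ge-Cf\theta^4\big(\phi''^2/\phi'+\phi's^{-2}\big)|w|^2 .
\]
From the definition of $\phi$,
\[
\phi'\phi''\ge\frac{\phi'^2}{s^2}-\frac{CA^2\tau^2}{\ell s},\qquad\frac{\phi''^2}{\phi'}\lesssim\frac{\phi'}{s^4}+\frac{A\tau}{\ell^2s^2}.
\]
The positive term $\phi'^2s^{-2}$ absorbs $C\phi's^{-2}$ up to an error $O(s^{-2})$. Altogether, the terms containing $\phi$ are bounded below by
\[
-C\big(\tau_0^{-2}S_0^{-1}+A^2\ell^{-1}\big)\,p\,\tau^2|w|^2 .
\]
They are absorbed if $S_0$ is large and $\ell\gg A^2$.
\end{proof}

\subsection{A Carleman estimate near the holes}
With $S_0$ fixed, consider the two points which lie on the line through $z_1,z_2$, outside the segment joining them, at distance $2S_0+1$ from the nearer center. Let $\cO$ be the union of the unit balls around these points. On $\cO$ we have $4S_0\le s\le4S_0+4$. In the coordinates $y$ the two balls are fixed, up to a rotation, independently of $d$.

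\begin{lemma}\label{l:carl}
There are $A_1,\kappa_1>0$ such that, for small $\delta$, modes with $\tau\ge\tau_0$ and $\kappa\le\kappa_1$ satisfy
\[
\|U\|_{loc}\lesssim e^{A_1\tau}\big(\|\partial U\|_{L^2(\cO)}+\|F\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}
We work near one hole, in a fixed shell $\mathcal A=\{2.05M\le\varrho\le R'\}$ whose interior contains the corresponding parts of $\cK$ and $\overline\cO$. Let $\cO'$ be the ball with the same center and half the radius. By \cite[Lemma 1.1]{FI} there is a smooth function $\psi(y)$ which vanishes on $\partial\mathcal A$, is positive inside, and has no critical points in $\mathcal A\setminus\cO'$. Set
\[
G=e^{\alpha\psi},\qquad X=G\nabla\psi,\qquad\phi=\mu G/\alpha,\qquad q=\dv_S(G\nabla^S\psi)+\beta G,
\]
where $S$ refers to the Schwarzschild metric. Then $\nabla\phi=\mu X$ and $q-\dv X=\beta G+o(1)$.

Since $K$ is timelike in $\mathcal A$, we have $\la\nabla w,\nabla\bar w\ra\ge c|\partial w|^2-C\tau^2|w|^2$, and $\la\nabla\psi,\nabla\psi\ra\ge c$ off $\cO'$. In addition, off $\cO'$,
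\[
\nabla X(\xi,\xi)\ge-CG|\xi|^2,\qquad V\le C\mu^2G^2,\qquad XV\ge(c\alpha-C)\mu^2G^3,
\]
with constants independent of $\alpha$. We fix $\beta$ large and then $\alpha$ large. As $Bw=\mu(Zw+O(1)w)$, we have $\re(Bw\overline{Zw})\ge-C\mu|w|^2$. Hence, if $\mu/\tau$ is large,
\[
Q[w]+\re(Bw\,\overline{Zw})\gtrsim|\partial w|^2+\mu^2|w|^2\gtrsim|\mathbf e(J)| .
\]
For $\kappa\le\kappa_1$ small, \eqref{idint} now gives $\|e^\phi\partial U'\|_{L^2}\lesssim\|e^\phi\Box U'\|_{L^2}$, where $U'$ is $U$ times a cutoff supported in the interior of $\mathcal A\setminus\cO'$.

Choose the cutoff to be $1$ outside $\cO$ wherever $\psi\ge\frac12\min_\cK\psi$. Summing over the two holes and using \eqref{Kbound}, we get
\[
\|\partial U\|_{L^2(\cK)}\lesssim e^{C\mu}\big(\|\partial U\|_{L^2(\cO)}+\|F\|_{L^2}\big)+e^{-c\mu}\|U\|_{loc}.
\]
We take $\mu$ to be a large multiple of $\tau$, and absorb the last term by Lemma~\ref{l:compact}.
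\end{proof}

\subsection{Proof of Proposition~\ref{p:mode}}
For $\tau\le\tau_0$ the result follows from Lemma~\ref{l:low}, and for $\kappa\ge\kappa_1$ from Lemma~\ref{l:compact}. In the remaining case we apply Lemma~\ref{l:ell} and \eqref{idint} to
\[
U'=\chi(s/S_0)U,\qquad w=e^\phi U',
\]
taking $e^\ell\ge5S_0$. Until $A$ is fixed, we display all dependence on it.

As $S_0>6R$, the source $F$ vanishes on the support of $U'$. Thus $\Box U'$ is supported in the tube $S_0\le s\le2S_0$. There $\theta\approx\rho^{-1/2}\gtrsim v$. If $\rho=\rho_i$, then \eqref{theta} and \eqref{sbounds} give
\[
|\la\nabla s,\nabla U\ra|\lesssim\rho^{-\frac12}|e_i\times\nabla_xU|+\rho^{-1}|\partial U|=:I .
\]
Together with \eqref{Kbound}, this shows that $|\Box U'|\lesssim I$ and $|Zw|\lesssim Ae^\phi I$ in the tube. Although the tube has length about $d$, we have $\|I\|_{L^2}\lesssim\|U\|_{loc}$ there, uniformly in $d$. By \eqref{Kbound} we also have $|\mathbf e(J)|\le C_A|\partial U|^2$, and $J$ is supported in the region which defines $E_{out}$. Therefore
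\begin{equation}\label{step1}
\int p|\partial w|^2dx\lesssim C_A\kappa E_{out}[U]+Ae^{2\phi(2S_0)}\|U\|_{loc}^2 .
\end{equation}

On $\cO$ we have $p\gtrsim1$ and $e^{\phi(4S_0)}|\partial U|\lesssim A|\partial w|$. Moreover $\phi(2S_0)\le\phi(4S_0)-A\tau$ and $\phi\leq0$. So Lemma~\ref{l:carl} gives
\begin{equation}\label{step2}
e^{2\phi(2S_0)}\|U\|_{loc}^2\lesssim e^{2(A_1-A)\tau}\Big(A^2\int p|\partial w|^2dx+\|F\|_{L^2}^2\Big).
\end{equation}
Fix $A>A_1$ so that $A^3e^{2(A_1-A)\tau_0}$ is small. Then the left sides of \eqref{step1} and \eqref{step2} are both bounded by the right side of \eqref{mode}. For $r\ge3d$ we have $w=U$ and $p\gtrsim r^{-5/4}$. This proves \eqref{mode} with $A_0=2AS_1$. \qed

\subsection{The flux through the horizons}
Let $\zeta$ be a cutoff which equals $1$ outside the balls $\rho_i<2M_i$, is a nondecreasing function of $\rho_i$ inside them, and vanishes near $\partial\M$. The contribution of the holes to the $K$ energy identity is
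\[
\cH[U]=\sum_i\int_{\rho_i\le2.1M_i}\big(2\kappa\zeta\,\T[U](K,-\nabla t)+\T[U](K,\nabla\zeta)\big)d\mu .
\]
It has no sign, because of superradiance. We show that its negative part is small enough to be controlled by \eqref{mode}.

\begin{proposition}\label{p:hor}
There is $\eta>0$ with the following property. For each $\epsilon>0$ there are a cutoff $\zeta$ and constants $c_\epsilon,C_\epsilon>0$ such that, for small $\delta$, all modes satisfy
\begin{equation}\label{hor}
c_\epsilon E_{eh}[U]\le\cH[U]+\epsilon e^{-A_0\tau}\|U\|_{loc}^2+C_\epsilon\|F\|_{L^2}^2 ,
\end{equation}
where $E_{eh}$ is the energy in the two shells $0\le\rho_i-2M_i\le2\eta$.
\end{proposition}

\begin{proof}
We work near one hole, with the notation of Section~\ref{ss:red} and with $z=\varrho-2M\le M/10$. In this proof let
\[
f=\varrho^{-2}(z+\eta)^{-\frac14},\qquad p=\frac f{4(z+\eta)},\qquad X=-f\nabla\varrho+\alpha(1-\chi(z/\eta))N,\qquad q=0 .
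\]
For $\tau\le\tau_1$ we take $\phi=0$. For $\tau>\tau_1$ we define $\phi(\varrho)\le0$ by
\[
h\phi'=k=-c_0\tau\chi\Big(\frac z{2\eta}\Big)^2,\qquad\phi=0\ \text{ for }z\le2\eta .
\]
The constants $c_0,\eta,\alpha,\tau_1$ are chosen in this order.

\emph{Positivity of the divergence.} In Schwarzschild,
\[
\nabla^2\varrho(\nabla w,\nabla w)=\frac M{\varrho^2}\la\nabla w,\nabla\bar w\ra-\frac{3M-\varrho}{\varrho^2}|\nabla_\omega w|^2,\qquad\dv(-f\nabla\varrho)=ph-\frac{2Mf}{\varrho^2}.
\]
Hence the part $-f\nabla\varrho$ of $X$ contributes to $Q[w]$ the expression
\[
\Big(\frac{4f}\varrho+p\Big)|a+hb|^2+p|a|^2+\Big(\frac{2f(3M-\varrho)}{\varrho^2}-ph\Big)|\nabla_\omega w|^2+\big(pk^2-f(k^2)'\big)|w|^2,
\]
where $k=0$ if $\tau\le\tau_1$. For $0\le z\le M/10$ we have $ph\le f/(4\varrho)$, so the third coefficient is positive. Also $|a|=\tau|w|$, and $f(k^2)'\le\frac12p\tau^2$ if $c_0$ is a small absolute constant. The expression is thus nonnegative for $z\ge0$, and controls $|\partial w|^2$ for $z\ge\eta$.

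Since $\int dz/h$ diverges at $0$, we can fix $\eta$ so small that
\begin{equation}\label{phismall}
\phi\le-A_0\tau\qquad\text{for } z\ge M/20,\ \tau>\tau_1 .
\end{equation}
By \eqref{red}, for small $\alpha$ we have $Q[w]\gtrsim|\partial w|^2$ on $0\le z\le M/10$, uniformly in $\tau$. By continuity this persists for the metric $g$ and for $z\ge-\eta_1$, with some $0<\eta_1<\eta$.

On the support of $\phi'$ we have $Zw=-2f\la\nabla\varrho,\nabla w\ra$ and $\phi'\le0$. Therefore
\[
\re(Bw\,\overline{Zw})\ge-\frac{f|\Box\phi|^2}{4|\phi'|}|w|^2\ge-C\tau|w|^2 ,
\]
which is absorbed if $\tau_1$ is large.

Now apply \eqref{idint} with the cutoff $\zeta\zeta_1$, where $\zeta_1=1-\chi(20z/M)$ and $\zeta$ is supported in $z\ge-\eta_1$. The term containing $\nabla\zeta_1$ is $O(e^{-A_0\tau}\|U\|_{loc}^2)$. For $\tau>\tau_1$ this follows from \eqref{phismall} and \eqref{Kbound}, and for $\tau\le\tau_1$ it is trivial. We obtain
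\begin{equation}\label{horJ}
c\int\zeta\zeta_1|\partial w|^2d\mu+\int\big(\la J,\nabla\zeta\ra+2\kappa\zeta\zeta_1\mathbf e(J)\big)d\mu\le C\big(e^{-A_0\tau}\|U\|_{loc}^2+\|F\|_{L^2}^2\big),
\end{equation}
with $c,C$ independent of $\zeta$.

\emph{Comparison with the $K$ energy.} Let $\beta>0$ be small. For $z\ge2\eta$ the field $K$ is uniformly timelike and $|\mathbf e(J)|\lesssim|\partial U|^2$. Hence
\begin{equation}\label{compare}
\T[U](K,-\nabla t)+\beta\zeta_1\mathbf e(J)\ge0
\end{equation}
there. For $z\le2\eta$ we have $w=U$ and $J=\T[U](X,\cdot)$. In Schwarzschild, $K-\beta f\nabla\varrho$ is future directed for $z\ge0$, and its squared length is $-h(1-\beta^2f^2)$. Adding the multiple of $N$, we see that $K+\beta X$ is future timelike on $0\le z\le2\eta$. It remains so on $-\eta_2\le z\le2\eta$, for some $\eta_2\leq\eta_1$ which depends on $\beta$.

Let $\zeta$ increase from $0$ to $1$ on $[-\eta_2,-\eta_2/2]$. For small $\delta$, the field $K+\beta X$ is future timelike for $g$ on $-\eta_2\le z\le2\eta$, and $\nabla\zeta$ is future causal or zero. So \eqref{compare} holds on the support of $\zeta$, and $\T[U](K,\nabla\zeta)+\beta\la J,\nabla\zeta\ra\ge0$. Multiplying \eqref{horJ} by $\beta$ and summing over the holes gives \eqref{hor}, provided that $2C\beta\le\epsilon$.
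\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Write $E_0=E[u](0)$. Standard energy estimates give $E[u](t)\lesssim e^{Ct}E_0$. Let $\kappa_*\ge0$ be the infimum of those $\kappa>0$ for which a bound $E[u](t)\le C_\kappa e^{2\kappa t}E_0$ holds for all solutions. Fix $\kappa>\kappa_*$, and for a function $H$ of time write
\[
\av H=\int_0^\infty e^{-2\kappa t}H(t)\,dt .
\]
The quantity $G=\kappa\av{E_{out}[u]}$ is finite. All constants below are independent of $\kappa$.

\emph{Decomposition into modes.} Let $\tilde u$ solve $\Box_\tg\tilde u=0$ with data $\chi(2\rho/R)(u_0,u_1)$, and set
\[
u^\sharp=\vartheta(t)\big(u-\chi(\rho/R)\tilde u\big).
\]
By finite speed of propagation, $\Box u^\sharp$ is supported in $\{\rho\le3R\}$. By Lemma~\ref{l:fill}, $\|\Box u^\sharp\|^2_{L^2L^2}\lesssim E_0$. For each $\lambda\in\R$ the function
\[
U_\lambda=\int_\R e^{i(\lambda+i\kappa)t'}u^\sharp\circ\Phi_{t'}\,dt'
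\]
is a mode. By Plancherel's theorem, $\int H[U_\lambda]d\lambda=2\pi\av{H[u^\sharp]}$ for each of the $K$ invariant forms $H$ which appear in \eqref{mode} and \eqref{hor}.

We integrate these two estimates in $\lambda$. The contribution of $\tilde u$ is bounded by Lemma~\ref{l:fill}, and near the holes $u^\sharp=u$ for $t\ge1$. We obtain
\begin{gather}
\av{E_{far}[u]}+\int e^{-A_0|\lambda+i\kappa|}\|U_\lambda\|_{loc}^2d\lambda\le C(G+E_0),\label{t1}\\
c_\epsilon\av{E_{eh}[u]}\le\av{\cH[u]}+C\epsilon G+C_\epsilon E_0,\label{t2}
\end{gather}
where $C$ does not depend on $\epsilon$.

\emph{The energy identity.} Let
\[
Y=K+\chi(r/d-2)(\partial_t-K),\qquad E_Y(t)=\int_{\Sigma_t}\zeta\,\T[u](Y,-\nabla t)\,d\mu .
\]
The field $Y$ is uniformly future timelike in the region which defines $E_{out}$. Its deformation tensor vanishes for $r\le3d$. It is $O(|\Omega|+d^{-2})$ for $3d\le r\le4d$, and $O(r^{-2})$ for $r\ge4d$. Hence
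\begin{equation}\label{EY}
\frac d{dt}E_Y+\int_{\Sigma_t}\T[u](K,\nabla\zeta)\,d\mu=O(d^{-\frac14})E_{far}[u].
\end{equation}
Integration against $e^{-2\kappa t}$ gives
\[
\av{\cH[u]}+cG\le CE_0+Cd^{-\frac14}\av{E_{far}[u]}.
\]
We combine this with \eqref{t1} and \eqref{t2}, fix $\epsilon$ small, and then take $\delta$ small. It follows that
\begin{equation}\label{t3}
G+\av{E_{far}[u]}+\av{E_{eh}[u]}\lesssim E_0 .
\end{equation}

To recover the full energy, add to $E_Y$ a large multiple of the energies of the vector fields $(1-\chi(z/\eta))N$ at the two holes. The sum $\mathcal E$ is comparable to $E[u]$. By \eqref{red} and \eqref{EY}, since the flux through $\partial\M$ is nonnegative,
\[
\frac d{dt}\mathcal E+\sum_i\|\partial u\|^2_{L^2(\rho_i\le2M_i+\eta)}\lesssim E_{far}[u]+E_{eh}[u].
\]
Using \eqref{t3} we arrive at
\begin{equation}\label{t4}
\sup_{t\ge0}e^{-2\kappa t}E[u](t)+\kappa\av{E[u]}+\av{E_{far}[u]}+\sum_i\av{\|\partial u\|^2_{L^2(\rho_i\le2M_i+\eta)}}\lesssim E_0 .
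\end{equation}

\emph{Removing the exponential weight.} By monotone convergence, \eqref{t4} also holds for $\kappa=\kappa_*$. Suppose that $\kappa_*>0$; we argue as in Datko's theorem \cite{Dat}. Since $K$ is Killing, \eqref{t4} may be applied starting from any time $t\le T$. This gives
\[
\kappa_*Te^{-2\kappa_*T}E[u](T)\lesssim\kappa_*\int_0^Te^{-2\kappa_*t}E[u](t)\,dt\lesssim E_0 .
\]
For some large $T$ we thus have $E[u](T)\le\frac12e^{2\kappa_*T}E_0$ for all solutions. Iterating this bound contradicts the definition of $\kappa_*$. Hence $\kappa_*=0$, and \eqref{t4} becomes \eqref{bdd}.

\emph{Decay.} Restrict the integral in \eqref{t1} to $|\lambda|\le\Lambda$, apply Plancherel's theorem, and let $\kappa\to0$. By Fatou's lemma we get \eqref{led} with $\vartheta u$ replaced by $u^\sharp$. The difference $\vartheta u-u^\sharp$ is covered by Lemma~\ref{l:fill}, so \eqref{led} holds.

Applying \eqref{bdd} to $K^ju$ and using the vanishing moments of $\psi_0$, we find
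\[
\sup_t\|\vartheta u-u_{<\Lambda}\|_{loc}^2\lesssim_k\Lambda^{-2k}\sum_{j\le k}E[K^ju](0).
\]
The function $\|u_{<\Lambda}(t)\|_{loc}$ is Lipschitz and square integrable, so it tends to zero. Hence so does $\|u(t)\|_{loc}$. The choice $\Lambda=1+(2A_0)^{-1}\log T$ gives \eqref{logdecay}. \qed

\section{Noncircular orbits}

We now turn to Case B. The slice $\M'=\M\cap\{x_3=0\}$ is totally geodesic, and we look for a ray inside it. Causal curves are future directed and are parametrized by $t$; their speed is bounded. As before, $v=d^{-1/2}$. We denote by $o(t)=\frac12(z_1+z_2)$ the midpoint of the binary, and call $\{\rho_1=\rho_2\}$ the bisector.

\subsection{Light rays}\label{ss:rays}
We need three observations.

(a) \emph{Capture.} A causal curve which enters $\{\rho_i\le\frac74M_i\}$ cannot come out again, since $\nabla\rho_i$ is future timelike there. Moreover, a null geodesic which reaches $\rho_i=\frac52M_i$ from outside enters this set. In Schwarzschild this holds because the potential $h/\varrho^2$ is increasing for $\varrho<3M$. The relevant initial conditions form a compact set, so by (iii) it also holds for $g$.

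(b) \emph{Straight flight.} Let $\mathbb D_i=\{\rho_i\le d^{1/2}\}$. By (ii), null geodesics satisfy $|\dot x|=1+O(\rho^{-1})$ and $|\ddot x|\lesssim\rho^{-2}$. On a time interval spent outside both discs, $\dot x$ changes by only $O(v)$. Indeed, as long as $\dot x$ stays near a unit vector $\omega$, the functions $(x-z_i)\cdot\omega$ increase at rate at least $\frac12$. Then $\int\rho_i^{-2}dt\lesssim d^{-1/2}$, and a continuity argument applies.

(c) \emph{Alternation.} A null geodesic which leaves $\mathbb D_i$ cannot return to it before meeting the other disc. By (b) such an excursion would stay in $\rho_i\lesssim d^{1/2}$, and there $\rho_i^2$ is a strictly convex function of $t$.

Let $\mathbf n_{ij}=(z_j-z_i)/L$. By (b), a flight from $\mathbb D_i$ to $\mathbb D_j$ has velocity $\mathbf n_{ij}+O(v)$. It crosses the bisector exactly once, at distance $O(d^{1/2})$ from $o(t)$.

\subsection{Fastest curves}
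A curve in $\M'$ with both endpoints on the timelike curve $(t,o(t))$ defines an element of the fundamental group of $\M'$. This group is free on two generators $a_1,a_2$, where $a_i$ goes once around the $i$th hole without crossing the bisector.

For a word $W$, let $T(W)$ be the infimum of the times $t$ such that some causal curve in the class $W$ joins $(0,o(0))$ to $(t,o(t))$. One can run from the midpoint to $\partial\mathbb D_i$, go around this circle and return, all at speed $1-O(v)$. Hence
\begin{equation}\label{loop}
T(Wa_i)\le T(W)+L(T(W))+O(d^{\frac12}).
\end{equation}
Since speeds are bounded, we also have $T(Wa_i^n)\to\infty$ as $n\to\infty$.

\begin{lemma}\label{l:fermat}
Let $W_k=a_{i_1}^{n_1}\cdots a_{i_k}^{n_k}$ for $0\le k\le\bar k$, where $\bar k\geq1$, the indices $i_k$ alternate and $n_k\ge1$. Let $T_k=T(W_k)$. Then there is a null geodesic $\gamma$, defined for $0\le t\le T_{\bar k}$, which stays in $\{\rho_i>\frac52M_i,\ r\le3d\}$ and meets the bisector exactly at times $0=t_0<\dots<t_{\bar k}=T_{\bar k}$. These satisfy
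\[
|t_k-T_k|\lesssim d^{\frac12},\qquad t_k-t_{k-1}\gtrsim d .
\]
For $0<k<\bar k$ the crossing at $t_k$ belongs to a flight between the discs.
\end{lemma}

\begin{proof}
By (a), a minimizing sequence for $T(W_{\bar k})$ stays away from $\partial\M$. A subsequence converges uniformly to a causal curve $\gamma$ in the same class, which arrives at time $T_{\bar k}$.

A causal curve which is not an unbroken null geodesic can be deformed, with fixed endpoints, into a timelike curve \cite[Proposition 4.5.10]{HE}. Its arrival can then be made earlier. It follows that $\gamma$ is a null geodesic. It also follows that $\gamma$ has no \emph{shortcut}: no segment of $\gamma$ is homotopic, with fixed endpoints, to a causal curve which is not a null geodesic.

By (a), $\gamma$ avoids $\{\rho_i\le\frac52M_i\}$. By (b) and (c), it consists of a straight leg from the midpoint to a disc, then visits to the two discs in alternation, joined by flights, and finally a straight leg to the midpoint. In particular $r\le3d$ along $\gamma$, and its meetings with the bisector are separated by times $\gtrsim d$.

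The piece between two consecutive meetings lies on one side of the bisector. If we join its ends to the midpoint along the bisector, it represents a power $a_i^n$. Here $n\neq0$: both ends are within $O(d^{1/2})$ of the midpoint, so for $n=0$ a timelike curve near the midpoint would be a shortcut. The pieces therefore spell a reduced word, which must be $W_{\bar k}$.

From $\gamma(t_k)$ one can reach the midpoint in time $O(d^{1/2})$, so $T_k\le t_k+O(d^{1/2})$. Conversely, suppose that $t_k>T_k+Cd^{1/2}$ with $C$ large. Then a fastest curve for $W_k$, followed by a timelike curve to $\gamma(t_k)$, would be a shortcut.
\end{proof}

\subsection{The blue shift}
Let $\xi$ be the momentum covector of $\gamma$ for an affine parametrization. On the side of the $i$th hole define the frequency
\[
\omega=\omega_i=-\xi_0-\dot z_i\cdot\xi_x .
\]
There $\partial_t+\dot z_i\cdot\nabla_x$ is uniformly timelike along $\gamma$, so $\omega\approx|\xi|$. Hamilton's equations, \eqref{slow} and the bound $|\ddot z_i|\lesssim d^{-2}$ give
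\[
\Big|\frac d{dt}\log\omega_i\Big|\lesssim d^{-2}.
\]
At a crossing from side $i$ to side $j$ we have $\xi_x=\omega_i(\mathbf n_{ij}+O(v))$. Since $|\ddot L|\lesssim d^{-2}$, it follows that
\[
\frac{\omega_j}{\omega_i}=1+(\dot z_i-\dot z_j)\cdot\mathbf n_{ij}+O(v^2)=1-\dot L(T_k)+O(d^{-1}).
\]
There are $O(1+T/d)$ crossings before time $T$. Hence, if $T_{\bar k-1}<T\le T_{\bar k}$,
\begin{equation}\label{doppler}
\log\frac{\omega(T)}{\omega(0)}=-\sum_{k=1}^{\bar k-1}\dot L(T_k)+O(1+Td^{-2}).
\end{equation}

Given $T>0$, we choose the exponents $n_k$ inductively, starting from $T_0=0$.
\begin{itemize}
\item If $\dot L(T_k)\le0$, take $n_{k+1}=1$.
\item If $\dot L(T_k)>0$, let $t_*$ be the first zero of $\dot L$ in $(T_k,T)$, or $t_*=T$ if there is none. Take the least $n_{k+1}\ge1$ for which $T_{k+1}\ge t_*$. By \eqref{loop}, $T_{k+1}=t_*+O(d)$.
\end{itemize}
By Lemma~\ref{l:fermat}, $T_{k+1}-T_k\gtrsim d$. We stop at the first index $\bar k$ with $T_{\bar k}\ge T$.

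For $0<k<\bar k$, the time $T_k$ is within $O(d)$ of a time at which $\dot L\le0$. Therefore
\[
-\dot L(T_k)\ge(-\dot L(T_k))_+-O(d^{-1}).
\]
On the other hand, for $0\le k<\bar k$,
\[
\int_{T_k}^{\min(T_{k+1},T)}\Big(-\frac{\dot L}L\Big)_+dt\le(-\dot L(T_k))_++O(d^{-1}).
\]
In the first case this follows from \eqref{loop}. In the second case the integrand vanishes up to $t_*$ and is $O(d^{-2})$ afterwards. Summing over $k$ and using \eqref{doppler}, we conclude that
\begin{equation}\label{blue}
\log\frac{\omega(T)}{\omega(0)}\ge\int_0^T\Big(-\frac{\dot L}L\Big)_+dt-C(1+Td^{-2}).
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{growth}]
We use Sbierski's theorem on the energy of Gaussian beams \cite{Sb}. It states that, given an affinely parametrized null geodesic $\gamma$, a future timelike vector field $Y$ and a finite time $T$, there are solutions with smooth compactly supported data whose $Y$ energy on $\Sigma_t$ is arbitrarily close to $-\la Y,\gamma'\ra|_{\gamma\cap\Sigma_t}$, for all $0\le t\le T$. It applies in our setting because $\partial\M$ is spacelike and outgoing, so that $\M\cap\{t\ge0\}$ is the future domain of dependence of $\Sigma_0$.

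Take $Y=-\nabla t$ and the geodesic constructed above. The $Y$ energy is comparable to $E$, and $-\la Y,\gamma'\ra\approx\omega$, with constants independent of $T$. Thus \eqref{lower} follows from \eqref{blue}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{kepler}]
The metric \eqref{super} satisfies our hypotheses, with $C_0$ depending on $e$ and on the masses. If $e=0$ we apply Theorem~\ref{main}. If $e>0$, then in each period $L$ decreases from $(1+e)d/2$ to $(1-e)d/2$, and $P\approx d^{3/2}$. By Theorem~\ref{growth}, the squared norm of the evolution from time $0$ to time $nP$ in the energy space is at least
\[
c\Big(\frac{1+e}{1-e}\Big)^n\exp(-Cnd^{-\frac12}).
\]
The statement about residual data now follows from the uniform boundedness principle.
\end{proof}

\end{document}
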